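\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[a4paper, total={15cm, 24cm}]{geometry}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\w}{\omega}
\newcommand{\W}{\Omega}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\vph}{\varphi}
\newcommand{\les}{\lesssim}
\newcommand{\out}{\mathrm{out}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\el}{\mathrm{el}}
\newcommand{\ff}{\mathbf{f}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\slim}{s-lim}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\title{Undressing several electrons}
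\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Scattering states of an arbitrary number of electrons and photons are constructed in nonrelativistic quantum electrodynamics with no infrared cutoff. The model is the translation invariant Pauli--Fierz Hamiltonian with spin, Coulomb repulsion and a fixed ultraviolet cutoff. The charge is assumed small, independently of the number of electrons. Earlier constructions in models of this type were confined to one infraparticle. Following an idea of Herdegen, we pass to the gauge in which $x\cdot A(x)=0$. In this gauge the electrons tend to free wave packets, with no infrared cloud and no logarithmic phase. The resulting wave operator is isometric. On its range we determine the asymptotic velocities, the outgoing radiation field and the energy. Asymptotic completeness is not addressed.
\end{abstract}

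\section{Introduction}

Scattering theory for particles with short-range forces proceeds in two steps. One first finds the states of a single particle. One then shows that a product of such states, with distinct velocities, approximates a solution of the full dynamics at large times. For charged particles this scheme meets three obstacles.\\
1/ The field of a moving electron contains infinitely many photons, so the lowest energy at a fixed momentum is in general not an eigenvalue \cite{hh08}.\\
2/ Outgoing electrons are accompanied by a cloud of radiation, which depends on all their velocities.\\
3/ The interaction of two electrons decays like $1/t$, and produces a phase diverging like $\log t$.

The formal remedies are due to Bloch and Nordsieck \cite{bn37}, Dollard \cite{dol64}, and Kulish and Faddeev \cite{kf70}. The standard setting for their mathematical justification is that of nonrelativistic quantum particles coupled to a massless field: a scalar field in the Nelson model, and the Maxwell field in the Pauli--Fierz model.

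For \emph{one} electron the third obstacle is absent. Developing the programme of Fr\"ohlich \cite{fro73}, Pizzo \cite{piz03,piz05} constructed the scattering states of one electron in the Nelson model at small coupling. Chen, Fr\"ohlich and Pizzo \cite{cfp10,cfp09} did the same for one spinless electron in the Pauli--Fierz model. A simpler construction for the Nelson model was given by Beaud, Dybalski and Graf \cite{bdg24}.

Much less is known for several particles. In the Nelson model, Dybalski and Pizzo constructed the scattering states of two infrared-regular particles (`atoms') \cite{dp14}, and of one atom and one electron \cite{dp22}. A formula for two electrons was proposed by Dybalski \cite{dyb17}, without a proof of convergence. Morchio and Strocchi \cite{ms16} controlled both the clouds and the Coulomb phases, in a model whose charges are classical and do not recoil when they radiate. We refer to \cite{dd23} for a review. As far as we know, the existence of scattering states of two or more electrons has remained open in both models. In this article we prove it for the Pauli--Fierz model.

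The idea comes from the work of Herdegen. He showed that for a Schr\"odinger or Dirac particle in an external long-range field no modification of the free dynamics is needed, if one chooses a gauge in which $x\cdot A(x)$ vanishes asymptotically \cite{her19,her20}. In \cite{her23} he used a quantum version of such a gauge in first order perturbation theory, and found that the Dirac field tends to a free field with no dressing. We apply this choice of gauge to the exact dynamics of $N$ interacting electrons.

The article is organized as follows. Section \ref{main} defines the model and describes the method. Section \ref{rep} introduces a convenient representation of the photon field, and Section \ref{one} the states of one electron. The gauge transformation is defined in Section \ref{gauge}, and used in Section \ref{app} to construct approximate solutions. The main results, Theorems \ref{out_thm} and \ref{out_prop}, are proved in Section \ref{out} and discussed in Section \ref{diss}. Three elementary tools are placed in the Appendix.

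\section{Main ideas}\label{main}

Let $\hh_0$ be the space of transverse functions in $L^2(\mR^3;\mC^3)$, and $\Fc(\hh_0)$ its Fock space, with vacuum $\W$.\footnote{The electron mass, $c$ and $\hbar$ are equal to one. Scalar products are antilinear in the first argument.} We write $\w=|k|$, and denote by $H_f$, $P_f$ and $\Nc$ the energy, momentum and number of photons. We set $\Phi(f)=a^*(f)+a(f)$ and $W(f)=\exp[a^*(f)-a(f)]$, so that
\begin{equation}\label{weyl}
 W(f)W(f')=e^{-i\im(f,f')}W(f+f')\,.
\end{equation}
Fix a real, radial function $\kappa\in C_c^\infty(\mR^3)$ with $\kappa(0)=(2\pi)^{-3/2}$. With $\mathbf e_a$ the standard basis of $\mR^3$, let
\[
 g_a(k)=\frac{\kappa(k)}{\sqrt{2\w}}\Big(\mathbf e_a-\frac{k_ak}{\w^2}\Big)\,,\quad
 g_x=e^{-ik\cdot x}g\,,\quad A(x)=\Phi(g_x)\,,\quad B=\nabla\times A\,.
\]
The Hamiltonian of $N$ electrons acts in $\Hc=L^2(\mR^3;\mC^2)^{\otimes N}\otimes\Fc(\hh_0)$, and is given by
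\begin{gather}
 H=\sum_{j=1}^N\Big[\tfrac12\big(p_j-eA(x_j)\big)^2-\tfrac e2\,S_j\cdot B(x_j)\Big]+C(x)+H_f\,,\label{ham}\\
 C(x)=e^2\sum_{j<l}\int\frac{\kappa^2}{\w^2}\cos\big(k\cdot(x_j-x_l)\big)\,dk\,,\nonumber
\end{gather}
where $S_j$ are the Pauli matrices. For all $e$ it is self-adjoint on $D(\sum_jp_j^2)\cap D(H_f)$ and bounded below \cite{hir02,hh08b}. The sign of $e$ plays no role, and we take $e>0$. We fix $p_0<1$ and consider electrons with momenta $|P|<p_0$.

Our aim is to find solutions which at large times have the form
\[
 e^{-itH}\Psi\approx U(t,x)\,\big(\text{free wave packets of electrons and photons}\big)\,,
\]
where $U$ is the transformation to the radial gauge. The proof has three elements.
\begin{itemize}[itemsep=0pt]
\item[(i)] An electron found at $x_j$ at a late time $t$ has a velocity close to $y_j=x_j/t$. Its coupling to a slowly varying potential is then $A^0-y_j\cdot A$, which vanishes in the radial gauge. The transformation $U$ is a function of the positions, and does not involve the dispersion relation of the electron.\footnote{Modifiers depending on positions were introduced in potential scattering by Yafaev \cite{yaf80}.} It accounts for the clouds and for the Coulomb phases together.
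\item[(ii)] At time $t$ we split the photons at the energy $t^{-0.99}$. The harder photons are either bound to one of the electrons or have escaped along the light cone, so each electron may be given its own copy of the hard field. The softer photons are shared by all electrons, and are treated by the gauge transformation.
\item[(iii)] One nonintegrable term survives. It is proportional to the difference between the velocity operator and $y_j$. Up to an integrable error it is a time derivative, and a small correction of the state removes it.
\end{itemize}

We close this section with some conventions. Throughout, $\delta=1/100$, and $\p^r$ stands for any partial derivative of order $r$. The constants implied by $\les$ and $O(\cdot)$ never depend on $t$, or on the scale indices $m,n$ introduced below. They may depend on the orders of derivatives and powers. In Section \ref{one} they depend otherwise only on $\kappa$ and $p_0$, and \emph{all smallness conditions on $e$ are imposed there}. Later constants may also depend on $N$ and on the asymptotic state. A quantity is called \emph{negligible} if it is $O(t^{-r})$ for every $r$.

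\section{Representation of the photon field}\label{rep}

A sharp cutoff in energy factorizes the Fock space, while a smooth one has good localization in position. We need both properties, and obtain them by adding modes which do not interact.\footnote{Noninteracting longitudinal modes were used for localization in \cite{ll04}, and a modified dispersion of noninteracting modes in \cite{fgs02}.}

Let $\kappa$ vanish for $\w\geq\Lambda$, and put $\s_m=2^{1-m}\Lambda$ for $m\geq0$. Choose smooth, real, radial functions $\eta_m$, $m\geq1$, with $\sum_m\eta_m^2=1$ for $k\neq0$. We take $\eta_1$ supported in $\w\geq\s_1/2$, and for $m\geq2$ we take $\eta_m(k)=\eta(k/\s_m)$ supported in $\s_m/2\leq\w\leq2\s_m$. Let $\w_*$ be a smooth function with $\w_*(k)\geq\max(|k|,\frac14)$, equal to $|k|$ for $|k|\geq\frac12$. We define
\[
 \hh=\bigoplus_{m\geq1}\hh^m\,,\qquad \hh^m=L^2(\mR^3;\mC^3)\,,
\]
and assign to a photon in the \emph{shell} $\hh^m$ the momentum $k$ and the energy $\s_m\w_*(k/\s_m)$. This energy equals $|k|$ on $\supp\eta_m$, and we denote it again by $\w$.

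The map $f\mapsto(\eta_mf)_m$ embeds $\hh_0$ isometrically in $\hh$ and intertwines energy and momentum. We identify $\hh_0$ with its image. Formula \eqref{ham}, read on $\Fc(\hh)=\Fc(\hh_0)\otimes\Fc(\hh_0^\perp)$, gives the sum of $H$ and the free energy of the second factor. We denote this operator also by $H$. The physical space $\Hc$, with the vacuum in the second factor, reduces it.

We write $f^m$, $f^{\leq n}$, $f^{>n}$ for the parts of $f$ in the indicated shells, and use the same superscripts for spaces and fields. Note that $\|\w^rg^{>n}\|\les\s_n^{r+1}$ for $r\geq-\frac12$. For $y\in\mR^3$, $|y|<1$, we put
\begin{equation}\label{cloud}
 f_y=\frac{e\,y\cdot g}{\w-k\cdot y}\,,\qquad \mu(y)=\int(\w-k\cdot y)|f_y|^2\,dk\,,
\end{equation}
where $y\cdot g=\sum_ay_ag_a$. The function $f_y$ is real, and for $y\neq0$ it is not square integrable. Let $\mu^m$ and $\mu^{>n}$ be the contributions of the indicated shells to $\mu$. Locally uniformly in $y$ one has
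\begin{equation}\label{cloud_est}
 \|\p_y^rf_y^m\|\les e\,,\qquad |\p_y^r\mu^m(y)|\les e^2\s_m\,.
\end{equation}

\section{States of one electron}\label{one}

Results of the type given in this section are known for sharp cutoffs \cite{piz03,che08,cfp09,fp10}, and our proof follows the iteration of Pizzo \cite{piz03}. We give it in full, since we need it in the representation of Section \ref{rep}.

\subsection{Mass shell}

Let $\Fc_n=\mC^2\otimes\Fc(\hh^{\leq n})$, with $\Fc_0=\mC^2$. We regard $\Fc_n$ as a subspace of $\Fc_{n+1}$. An electron coupled to the first $n$ shells has, at total momentum $P$, the Hamiltonian
\[
 H_n(P)=\tfrac12V_n^2-\tfrac e2\,S\cdot B^{\leq n}(0)+H_f\,,\qquad V_n=P-P_f-eA^{\leq n}(0)\,,
\]
acting in $\Fc_n$. Let $\|\cdot\|_D$ be the graph norm of $P_f^2+H_f$. For small $e$ the usual bounds of fields by $(H_f+1)^{1/2}$ show that $H_n(P)$ is self-adjoint on the domain of this operator. The graph norms are equivalent, uniformly in $n$ and for bounded $P$. The same bounds give $H_n(P)\geq\frac12V_n^2-O(e)$ for all $P$. We denote by $E_n(P)$ the infimum of the spectrum, and put $\nu=(1+p_0)/2$.

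\begin{lem}\label{one_lip}
For small $e$, $|P|\leq p_0$ and all $k$ one has $E_n(P-k)\geq E_n(P)-\nu|k|$.
\end{lem}
\begin{proof}
Let $e_n=\inf_PE_n(P)\geq-O(e)$. For a unit vector $\xi$ we have
\[
 2\big[(\xi,H_n(P)\xi)-e_n\big]=|P-P_\xi|^2+d_\xi
\]
with some $P_\xi$ and $d_\xi\geq0$. The square root of this function of $P$ has Lipschitz constant $1$. Hence so does the infimum $\varrho=[2(E_n-e_n)]^{1/2}$, and $E_n(P)-E_n(P-k)\leq\varrho(P)|k|$. Taking the vacuum as a trial vector we find $\varrho(P)^2\leq P^2+O(e)\leq\nu^2$.
\end{proof}

Complex conjugation in momentum space, combined with the second Pauli matrix, is an antiunitary map with square $-1$. It commutes with $V_n$ and $H_n(P)$, so all eigenvalues have even multiplicity (Kramers degeneracy, cf.\ \cite{lms09}). Suppose that $E_n(P)$ is an isolated double eigenvalue, with projection $\Pi_n$ and reduced resolvent $R_n=(H_n-E_n)^{-1}(1-\Pi_n)$. It then stays double for nearby $P$. Differentiation of the eigenvalue equation gives, with $v_n=\nabla E_n$,
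\begin{equation}\label{one_fh}
 \Pi_nV_n\Pi_n=v_n\Pi_n\,,\qquad
 (a\cdot\nabla)^2E_n=1-2\big(a\cdot(V_n-v_n)\psi,\,R_n\,a\cdot(V_n-v_n)\psi\big)
\end{equation}
for unit vectors $a\in\mR^3$ and $\psi\in\Ran\Pi_n$. By Lemma \ref{one_lip}, $|v_n|\leq\nu$. We put
\[
 b_n=\max_{|a|=1}\|R_n\,a\cdot(V_n-v_n)\Pi_n\|\,.
\]

\begin{thm}\label{one_shell}
For small $e$, all $n\geq0$ and $|P|\leq p_0$ the following holds.
\begin{itemize}[itemsep=0pt]
\item[(i)] $E_n(P)$ is a double eigenvalue, separated from the rest of the spectrum by at least $c_0\s_n$, where $c_0=(1-\nu)/8$. Moreover, $b_n\les\s_n^{-\delta}$.
\item[(ii)] $\|W(f^{n+1}_{v_n})^*\,\Pi_{n+1}W(f^{n+1}_{v_n})-\Pi_n\|\les e\s_n^{1-\delta}$.
\item[(iii)] $\nabla^2E_n=1+O(e)$, and $E_n$ converges in $C^2$ to a function $E$. With $v=\nabla E$ one has
\begin{equation}\label{one_en}
 |v-v_n|\les\s_n^{1-\delta}\,,\qquad |E-E_n+\mu^{>n}(v)|\les\s_n^{2-\delta}\,.
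\end{equation}
\end{itemize}
\end{thm}
\begin{proof}
For $n=0$ we have $H_0=P^2/2$ and $b_0=0$. Assume the first sentence of (i) for some $n$, and write $\s=\s_n$. Let $H_f'$, $P_f'$ and $\Nc'$ refer to the shell $n+1$.

\emph{The gap.} On $\Fc_{n+1}$ let
\[
 V=V_n-P_f'\,,\qquad K_0=H_n(P-P_f')+H_f'\,,\qquad M=K_0-E_n+\s\,.
\]
These operators commute with $\Nc'$. Lemma \ref{one_lip} gives $K_0-E_n\geq(1-\nu)H_f'\geq c_0\s\Nc'$. Thus $K_0$ has the ground state projection $\Pi_n$ and a gap of at least $c_0\s$, and
\begin{equation}\label{one_M}
 \Nc'+1\les M/\s\,,\qquad V^2\les M+1\les M/\s\,.
\end{equation}
Put $f=f^{n+1}_{v_n}$ and $W=W(f)$. Then $W^*V_{n+1}W=V-Z$, where
\[
 Z=\Phi(d)+z\,,\qquad d=kf+eg^{n+1}\,,\qquad z=(f,kf)+2e(g^{n+1},f)\,,
\]
and $\|d\|+|z|\les e\s$. By \eqref{cloud} we have $v_n\cdot d=\w f$ and $W^*H_f'W=H_f'+v_n\cdot Z-\mu^{n+1}(v_n)$. Therefore
\[
 K:=W^*H_{n+1}W+\mu^{n+1}(v_n)=K_0+I\,,\qquad I=-Z\cdot(V-v_n)+I_2\,.
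\]
Here $I_2$ consists of $\frac12Z^2$, the commutator $-\frac12\sum_a[V_a,Z_a]$ and the new spin term, so $\|I_2\xi\|\les e\s^2\|(\Nc'+1)\xi\|$. From \eqref{one_M} we get
\begin{equation}\label{one_I}
 \|VM^{-1}\|\les\s^{-1}\,,\qquad \|ZM^{-1}\|\les e\,,\qquad \|IM^{-1}\|\les e\,.
\end{equation}
By the Neumann series, $K$ has two eigenvalues within $O(e\s)$ of $E_n$, and the rest of its spectrum lies above $E_n+(c_0-O(e))\s$. By Kramers degeneracy the two eigenvalues coincide. Their value is $E'=E_{n+1}+\mu^{n+1}(v_n)$, and for small $e$ the gap exceeds $c_0\s/2=c_0\s_{n+1}$. This proves the first sentence of (i) for all $n$. It also follows that the reduced resolvent $R'$ of $K$ satisfies $\|MR'\|\les1$.

\emph{The eigenvectors.} Write a ground state of $K$ as $\psi'=\psi+\psi^\perp$, where $\psi=\Pi_n\psi'$. The equation $(K_0-E')\psi^\perp=-(1-\Pi_n)I\psi'$ and the adjoint of the last bound in \eqref{one_I} give
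\[
 \|\psi^\perp\|\les\|M^{-1}I\psi\|\les e\|\psi\|\,.
\]
We normalize $\|\psi\|=1$, and note that $\|M\psi'\|\les\s$. Let $w=(V-v_n)\psi$. This vector has no photons in the new shell, so $Z\cdot w=z\cdot w+a^*(d)\cdot w$. On the component with one new photon of momentum $k\in\supp d$, the operator $M$ acts as
\[
 M_k=H_n(P-k)+|k|-E_n+\s\geq\s\,.
\]
On $\Fc_n$ we have $M-M_k=k\cdot(V_n-k)+O(\s)$, whence $\|M_k^{-1}M\|\les1$ there. Thus $\|M_k^{-1}w\|\les\|M^{-1}w\|\les b_n$, and
\begin{equation}\label{one_perp}
 \|\psi^\perp\|\les e\s(1+b_n)\,.
\end{equation}
Since $(\psi,w)=0$, we have $(\psi,I\psi)=O(e\s^2)$. Also $\|I\psi\|\les e\s$. The identities $E'-E_n=(I\psi,\psi')$ and $v_{n+1}\|\psi'\|^2=(\psi',(V-Z)\psi')$ now give
\begin{equation}\label{one_step}
 |E'-E_n|\les e\s^2(1+b_n)\,,\qquad |v_{n+1}-v_n|\les e\s(1+b_n)\,.
\end{equation}

\emph{The bound on $b_n$.} From now on we take the components of all three-vectors along a fixed unit vector $a$. Put $w'=(V-Z-v_{n+1})\psi'$, $\xi=R_nw$ and $\xi'=R'w'$. Then
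\begin{equation}\label{one_ww}
 w'-w=(V-v_n)\psi^\perp-Z\psi'-(v_{n+1}-v_n)\psi'\,,
\end{equation}
so $\|R'(w'-w)\|\les e(1+b_n)$ by \eqref{one_I} and \eqref{one_perp}. Next,
\[
 R'w=R'(K_0-E_n)\xi=R'(K-E')\xi+R'(E'-E_n-I)\xi\,.
\]
On the right, the first operator is a projection and the second is $O(e)$. As $\|\psi'\|\geq1$, it follows that $1+b_{n+1}\leq(1+O(e))(1+b_n)$. For small $e$ the factor is at most $2^\delta$, which completes (i). Statement (ii) follows from \eqref{one_perp}, because both projections have rank two.

\emph{Convergence.} From $w=(K_0-E_n)\xi$ and $w'=(K-E')\xi'$ one obtains
\[
 (w',\xi')-(w,\xi)=(w'-w,\xi')+(\xi,w'-w)+\big((E'-E_n-I)\xi,\xi'\big)\,.
\]
We have $\|V\xi\|+\|V\xi'\|\les1+b_n$. Since $\xi\in\Fc_n$, also $\|I\xi\|\les e\s(1+b_n)$. With \eqref{one_ww}, the right side is $O(e\s(1+b_n)^2)$. By \eqref{one_fh} and \eqref{one_perp} we conclude that $|\nabla^2E_{n+1}-\nabla^2E_n|\les e\s_n^{1-2\delta}$. Summing this bound and \eqref{one_step} over $n$, and using \eqref{cloud_est}, we obtain (iii).
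\end{proof}

In particular, $v$ is injective on the ball $|P|\leq p_0$. The limit $E(P)$ is the lowest energy at momentum $P$ of the physical Hamiltonian with $N=1$. Indeed, Lemma \ref{one_lip} holds for that Hamiltonian too, and it shows that attaching free photons does not change the infimum. With the remaining shells attached as free photons, $H_n(P)$ converges in the norm resolvent sense to the operator with all shells coupled.

\subsection{Undressed vectors}

We denote by $a_m(k)$ the annihilation operator in the shell $m$.

\begin{thm}\label{one_vec}
For small $e$ and $|P|\leq p_0$ there exist isometries $\psi_n(P):\mC^2\to\Ran\Pi_n$ and $\vph(P):\mC^2\to\mC^2\otimes\Fc(\hh_0)$ with the following properties.
\begin{itemize}[itemsep=0pt]
\item[(i)] $\vph_n:=W(f_v^{\leq n})^*\psi_n$ satisfies $\|\vph_n-\vph\|\les\s_n^{1-\delta}$.
\item[(ii)] $\|\nabla_P\psi_n\|\les\s_n^{-\delta}$, \ $\|\Nc^s\p_P^r\psi_n\|_D\les\s_n^{-s-r}$, \ and \ $|\p_P^rv_n|\les\s_n^{-r}$.
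\item[(iii)] $a_m(k)\psi_n$ vanishes outside $\supp(\eta_m\kappa)$, and $\|\p_k^s\p_P^r\,a_m(k)\psi_n\|\les\s_n^{-2-s-r}$.
\end{itemize}
\end{thm}
\begin{proof}
Let $F_n=\sum_{m\leq n}f^m_{v_{m-1}}$ and $Q_n=W(F_n)^*\Pi_nW(F_n)$. Theorem \ref{one_shell}(ii) gives $\|Q_{n+1}-Q_n\|\les e\s_n^{1-\delta}$. If $J$ is the embedding of $\mC^2$ as $\mC^2\otimes\W$, then $J^*Q_nJ=1+O(e)$. We define
\begin{equation}\label{one_psi}
 \psi_n=\Pi_nW(F_n)J\,(J^*Q_nJ)^{-1/2}\,.
\end{equation}
The isometries $\tilde\vph_n=W(F_n)^*\psi_n=Q_nJ(J^*Q_nJ)^{-1/2}$ have increments $O(\s_n^{1-\delta})$. All arguments of the Weyl operators are real, so $\vph_n=W(F_n-f_v^{\leq n})\tilde\vph_n$. In passing to $n+1$ this argument acquires a term in the shell $n+1$, of norm $O(\s_n^{1-\delta})$ by \eqref{one_en}. In that shell $\tilde\vph_n$ is the vacuum. Hence $\vph_n$ has increments $O(\s_n^{1-\delta})$, and its limit $\vph$ satisfies (i).

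The operator $e^{z\Nc}H_n(P')e^{-z\Nc}$ depends analytically on $(P',z)$. As a map from the domain to $\Fc_n$, it differs from $H_n(P)$ by $O(|P'-P|+|z|)$. By the gap, its Riesz projection is analytic and bounded as a map into the domain, for $|P'-P|+|z|$ less than a fixed multiple of $\s_n$. By Cauchy's estimates, each $P$-derivative of $\Pi_n$ and each commutator with $\Nc$ costs a factor $\s_n^{-1}$. The same follows for the derivatives of $v_n=\frac12\operatorname{Tr}V_n\Pi_n$, and then for those of $F_n$ and $W(F_n)\W$. In addition, $\|\nabla\Pi_n\|\les b_n$ and $\|F_n\|+\|\nabla F_n\|\les\sqrt n$. Now (ii) follows from \eqref{one_psi}.

Let $g^B=-ik\times g$ be the form factor of $B(0)$. Commuting $a_m(k)$, $m\leq n$, through the eigenvalue equation gives the pull-through formula
\begin{equation}\label{one_pull}
 a_m(k)\psi_n=e\,\eta_m(k)\big[H_n(P-k)+|k|-E_n(P)\big]^{-1}\big(g(k)\cdot V_n+\tfrac12\,g^B(k)\cdot S\big)\psi_n\,.
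\end{equation}
By Lemma \ref{one_lip} the resolvent is $O(1/|k|)$ as a map into the domain. Differentiation gives (iii).

Finally, let $f\in\hh_0^\perp$ vanish near $k=0$. The right side of \eqref{one_pull} is $\eta_m$ times a transverse function independent of $m$, and so is $f^m_v$. Hence $a(f)\vph_n=0$ for large $n$. Such $f$ are dense in $\hh_0^\perp$, so $\vph$ contains only physical photons.
\end{proof}

For a square integrable function $F(P)$ with values in $\mC^2\otimes\Fc(\hh)$, supported in $|P|\leq p_0$, we define the wave packet
\begin{equation}\label{packet}
 [F]_t(x)=(2\pi)^{-3/2}e^{-iP_f\cdot x}\int e^{iP\cdot x-itE(P)}F(P)\,dP\,.
\end{equation}
The map $F\mapsto[F]_t$ is isometric. We write $[F]^n_t$ if $E$ is replaced by $E_n$. A free undressed electron with the spinor profile $h(P)$ is described by $[\vph h]_t$.

\section{Radial gauge}\label{gauge}

Let $x=(x_1,\dots,x_N)$, $t>0$ and $y=x/t$. We denote by $D=\p_t+\sum_jy_j\cdot\nabla_{x_j}$ the derivative along the ray with fixed $y$. If all $|y_j|<1$, we put $\ff_y=\sum_jf_{y_j}$ and
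\begin{gather}
 q(t,x)=e\sum_jy_j\cdot g_{x_j}\,,\nonumber\\
 \al(t,x)=i\int_0^te^{-i\w(t-\tau)}q(\tau,\tau y)\,d\tau
 =\sum_j\big(e^{-ik\cdot x_j}-e^{-i\w t}\big)f_{y_j}\,,\label{g_al}\\
 \ga(t,x)=\int_0^t\Big[\re(q,\al)-C-\sum_j\mu(y_j)\Big](\tau,\tau y)\,d\tau\,.\label{g_ga}
\end{gather}
The gauge transformation is the unitary operator in $\Hc$ given by
\begin{equation}\label{g_U}
 U_t=e^{i\ga(t,x)}W\big(\al(t,x)\big)\,.
\end{equation}
Where some $|y_j|\geq1$ we set $U_t=1$.

The Weyl operator in \eqref{g_U} is the exponential of the line integrals of the free potential along the segments from the origin to the points $(t,x_j)$.\footnote{In \cite{her23} an `almost radial' gauge is needed to obtain operators. Here the form factor $\kappa$ makes the line integrals well defined.} The phase $\ga$ accounts for the potentials produced by the charges themselves. The self-energy $-\mu$ has been subtracted, since it is contained in $E$. We shall use the gauge condition in the following form, which is checked by differentiating $W(\al')\W=e^{-\|\al'\|^2/2}e^{a^*(\al')}\W$. If $iD\al'=\w\al'-q'$, then
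\begin{equation}\label{g_tr}
 \big[iD-H_f+\Phi(q')\big]W(\al')\W=\re(q',\al')\,W(\al')\W\,.
\end{equation}
The pair $\al,q$ satisfies this assumption in each shell.

We call $y$ \emph{admissible} if the $y_j$ are distinct and $|y_j|<1$. In the next lemma functions of $(t,x)$ are regarded as functions of $(t,y)$.

\begin{lem}\label{g_phase}
Let $\rho_m=\re(q^m,\al^m)-\sum_j\mu^m(y_j)$. On compact sets of admissible $y$, for all $r,s$, one has $|\p_y^r\rho_m|\les\s_m(1+\s_mt)^{-s}$. Moreover, $|\p_y^r\ga|\les\log t$ and $|D\ga|\les1/t$ for $t\geq2$.
\end{lem}
\begin{proof}
We have
\[
 (q^m,\al^m)=\sum_{j,l}\int\eta_m^2\,(\w-k\cdot y_j)\,f_{y_j}\cdot f_{y_l}
 \Big[e^{itk\cdot(y_j-y_l)}-e^{-it(\w-k\cdot y_j)}\Big]dk\,.
\]
The first exponential with $j=l$ gives $\mu^m(y_j)$. The other phases are homogeneous of degree one in $k$, with nonvanishing gradient, and the amplitudes are symbols of order $-2$. Rescaling $k$ by $\s_m$ and integrating by parts gives the bound on $\rho_m$. The same argument applies to the part of $C$ with the factor $\eta_m^2$ inserted. It remains to sum over $m$ and integrate in time.
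\end{proof}

\section{Approximate solutions}\label{app}

We fix smooth spinor profiles $h_1,\dots,h_N$ with disjoint compact supports in $|P|<p_0$. We also fix a smooth $u\in\hh_0$ with compact support not containing $k=0$, and write $u_t=e^{-i\w t}u$.

The sets $K_j=v(\supp h_j)$ are compact and disjoint, and lie in the open unit ball. Choose $d>0$ such that $10d$ is less than their distances from each other and from the unit sphere. Let $K_j(r)$ be the $r$-neighborhood of $K_j$. We choose smooth functions with values in $[0,1]$ such that
\[
 \zeta_j=1\ \text{on}\ K_j(d)\,,\quad \supp\zeta_j\subset K_j(2d)\,,\qquad
 \beta_j=1\ \text{on}\ K_j(3d)\,,\quad \supp\beta_j\subset K_j(4d)\,,
\]
and put $\zeta=\prod_j\zeta_j(y_j)$ and $\beta_0=1-\sum_{j\geq1}\beta_j$.

Let $T_n=\s_n^{-1/(1-\delta)}$. Throughout this section $n$ is large and $T_n\leq t\leq T_{n+1}$. Thus $\s=\s_n$ is comparable to $t^{-1+\delta}$, $n\les\log t$, and $u\in\hh^{\leq n}$. Estimates of functions of $x$ are meant uniformly on $\supp\zeta$.

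\subsection{Separate hard fields}

Consider the one-photon space
\[
 \hh^\ex=\hh\oplus\hh^{\leq n}\oplus\dots\oplus\hh^{\leq n}\,,
\]
with summands numbered $0,1,\dots,N$. Let $H^\ex$ be given by \eqref{ham}, with the $j$th electron coupled to the shells $m\leq n$ of the summand $j$, and to the shells $m>n$ of the summand $0$.

In the Fock space of the summand $j$ we put
\[
 Y_j=p_j-eA^{\leq n}(x_j)\,,\qquad H^{(j)}=\tfrac12Y_j^2-\tfrac e2S_j\cdot B^{\leq n}(x_j)+H_f\,.
\]
On wave packets these operators act as $V_n$ and $H_n(P)$. We define
\[
 \chi_j=[\psi_nh_j]^n_t\,,\qquad
 \xi_j=-\big[R_n(V_n-v_n)\psi_nh_j\big]^n_t=\big[(\nabla\psi_n-\psi_n\psi_n^*\nabla\psi_n)h_j\big]^n_t\,.
\]
Integration by parts gives $y_j[F]_t^n=[v_nF]_t^n+t^{-1}[i\nabla F]_t^n$. Therefore, by Theorems \ref{one_shell} and \ref{one_vec},
\begin{equation}\label{a_hard}
\begin{gathered}
 (i\p_t-H^{(j)})\chi_j=0\,,\qquad (i\p_t-H^{(j)})\xi_j=(Y_j-y_j)\chi_j+O(t^{-1+\delta})\,,\\
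 \|\chi_j\|+\|Y_j\chi_j\|\les1\,,\qquad \|\xi_j\|+\|Y_j\xi_j\|\les t^\delta\,.
\end{gathered}
\end{equation}
All four vectors in the last line are negligible on bounded sets of $y_j$ outside $K_j(d)$. Indeed, there the $P$-gradient of the phase $t(P\cdot y_j-E_n)$ is at least $td/2$. By Theorem \ref{one_vec}(ii), each integration by parts gains a factor $(t\s)^{-1}\les t^{-\delta}$.

In the Fock space of the summand $0$ we take the coherent vector $\Theta=e^{i\ga_n}W(\al_n)\W$, where
\begin{equation}\label{a_theta}
 \al_n=\al^{>n}+e^{-i\w t}\big(u-\ff_y^{\leq n}\big)\,,\qquad
 \ga_n=\ga+t\sum_j\mu^{>n}(y_j)-\im(\al,u_t)\,.
\end{equation}
It contains all the soft photons, and those hard photons which are not bound. On functions of $(t,x)$ with values in this Fock space we define
\[
 Z_j=p_j-eA^{>n}(x_j)\,,\qquad
 L=i\p_t-H_f-C-\sum_jy_j\cdot Z_j=iD-H_f-C+\Phi(q^{>n})\,.
\]
The product $(\al,u_t)$ equals $-(\ff_y,u)$, which is constant along rays, plus an oscillatory integral which is negligible with all its derivatives. By \eqref{g_ga} and \eqref{g_tr},
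\begin{equation}\label{a_L}
 L\Theta=\Big[D\im(\al,u_t)-\sum_{m\leq n}\rho_m\Big]\Theta\,.
\end{equation}
By Lemma \ref{g_phase} the bracket is negligible with all its $x$-derivatives. This is the place where the radial gauge removes the long-range interaction.

Next we note that
\begin{equation}\label{a_sym}
 \|\p_x^r\al_n\|+|\p_x^r\ga_n|\les t^\delta\s^r\,.
\end{equation}
For $\al^{>n}$ this follows from the integral in \eqref{g_al}, which is $O(t\s)$, and in which each derivative gives a factor $1/t$ or $|k|\les\s$. For the other terms it follows from \eqref{cloud_est} and Lemma \ref{g_phase}. Conjugation with $e^{i\ga_n}W(\al_n)$ turns $Z_j$ into $p_j+c_j+\Phi(d_j)$, where
\[
 c_j=\nabla_j\ga_n+\im(\al_n,\nabla_j\al_n)-2e\re(g^{>n}_{x_j},\al_n)\,,\qquad
 d_j=-i\nabla_j\al_n-eg^{>n}_{x_j}\,.
\]
The derivatives of order $r\geq0$ of $c_j$ and $d_j$ are $O(t^{2\delta}\s^{1+r})$. Hence any product $Z^r$ of $r$ components of the $Z_j$ satisfies
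\begin{equation}\label{a_Z}
 \|Z^r\Theta\|\les t^{-r(1-3\delta)}\,.
\end{equation}
The operators $\nabla A^{>n}$ and $[H_f,A^{>n}]$ have form factors of norm $O(\s^2)$. Applied to $\Theta$ or $Z_j\Theta$ they give $O(t^{-2+3\delta})$. The potentials $A^{>n}$ at different points commute. Thus $[L,Z_j]$ is a combination of these two fields, of $\nabla_jC=O(t^{-2})$, and of $Z_j/t$. With \eqref{a_L} we get
\begin{equation}\label{a_LZ}
 \|LZ_j\Theta\|\les t^{-2+3\delta}\,.
\end{equation}

Let $\Xi_0=\chi_1\otimes\dots\otimes\chi_N$, and let $\Xi_j$ be this product with $\chi_j$ replaced by the three-vector $\xi_j$. We define
\[
 \Psi^\ex=\zeta\Big(\Xi_0\otimes\Theta+\sum_{j=1}^N\Xi_j\otimes Z_j\Theta\Big)\,.
\]
Here and below, vector indices on the two sides of $\otimes$ are contracted.

\begin{lem}\label{a_ex}
$\|(i\p_t-H^\ex)\Psi^\ex\|\les t^{-2+7\delta}$.
\end{lem}
\begin{proof}
The Leibniz rule gives
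\begin{multline*}
 (i\p_t-H^\ex)(\Xi\otimes\Theta')=\Big(i\p_t-\sum_lH^{(l)}\Big)\Xi\otimes\Theta'+\Xi\otimes L\Theta'\\
 -\sum_l\Big[(Y_l-y_l)\Xi\otimes Z_l\Theta'+\tfrac12\,\Xi\otimes Z_l^2\Theta'-\tfrac e2\,S_l\Xi\otimes B^{>n}(x_l)\Theta'\Big]\,.
\end{multline*}
For $\Xi_0\otimes\Theta$ the right side is $-\sum_l(Y_l-y_l)\Xi_0\otimes Z_l\Theta+O(t^{-2+6\delta})$, by \eqref{a_hard}, \eqref{a_L} and \eqref{a_Z}. For $\Xi_j\otimes Z_j\Theta$ the first term is $(Y_j-y_j)\Xi_0\otimes Z_j\Theta+O(t^{-2+4\delta})$. The other terms are $O(t^{-2+7\delta})$, by \eqref{a_hard}, \eqref{a_Z} and \eqref{a_LZ}. In the sum the leading terms cancel. Terms with a derivative of $\zeta$ are supported where some $y_j\notin K_j(d)$, and are negligible.
\end{proof}

\subsection{Return to one field}

Let $X=i\nabla_k$ be the photon position, acting in each shell. We define $b:\hh^\ex\to\hh$ by
\[
 b(F_0,\dots,F_N)=F_0^{>n}+\beta_0(X/t)F_0^{\leq n}+\sum_{j=1}^N\beta_j(X/t)F_j\,.
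\]
This is a contraction, because $\sum_{j\geq0}\beta_j^2\leq1$. Its second quantization $\Gamma(b)$ is a contraction too.\footnote{This is the adjoint of a partition of unity in Fock space of the kind introduced by Derezi\'nski and G\'erard \cite{dg99}.} We put
\[
 \Psi_n(t)=\Gamma(b)\Psi^\ex(t)\,.
\]

\begin{lem}\label{a_cook}
$\|(i\p_t-H)\Psi_n(t)\|\les t^{-2+7\delta}$.
\end{lem}
\begin{proof}
By Theorem \ref{one_vec}(ii) and \eqref{a_sym}, the vector $\Psi^\ex$ lies in the domain of $H^\ex$. For $r\leq2$ and each $s$, the norms of $\Nc^s\p_x^r\Psi^\ex$ are bounded by powers of $t$. The operator $c=i\p_tb-\w b+b\w$ is bounded uniformly in $t$, since $\w$ is Lipschitz uniformly in the shells. Hence $\Psi_n(t)$ is differentiable and lies in $D(H)$. By Lemma \ref{a_ex}, it suffices to show that
\[
 \big[(i\p_t-H)\Gamma(b)-\Gamma(b)(i\p_t-H^\ex)\big]\Psi^\ex
\]
is negligible.

Let $G_j\in\hh^\ex$ be the form factor of the $j$th electron in $H^\ex$. The components of $g_{x_j}-bG_j$ and $b^*g_{x_j}-G_j$ are, up to sign,
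\[
 (1-\beta_j)(X/t)\,g^{\leq n}_{x_j}\qquad\text{and}\qquad \beta_l(X/t)\,g^{\leq n}_{x_j}\,,\quad l\neq j\,.
\]
By Lemma \ref{loc} in Appendix \ref{apploc} they are negligible on $\supp\zeta$, together with their $x$-derivatives. We apply formula \eqref{sq_field} of Appendix \ref{appsq} twice to the kinetic terms, and once to the spin terms. This shows that their contributions are negligible. The potential $C$ commutes with $\Gamma(b)$.

The remaining operator $i\p_t-H_f$ contributes $d\Gamma(b,c)\Psi^\ex$. By \eqref{sq_dG}, it is enough to show that $c$ is negligible on the vector-valued one-photon function $a(\cdot)\Psi^\ex$. The operator $c$ vanishes on the shells $m>n$. On the other shells of the summand $j\geq0$ it equals
\[
 i\p_t\beta_j(X/t)+\w\,(1-\beta_j)(X/t)-(1-\beta_j)(X/t)\,\w\,.
\]
In a summand $j\geq1$ the function $a_m(k)\Psi^\ex$ has the form $e^{-ik\cdot x_j}F(k)$, by \eqref{packet}. Here $F$ obeys the assumption of Lemma \ref{loc} in the $L^2$ norm over $x$, by Theorem \ref{one_vec}(iii). In the summand $0$ we have
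\[
 a(k)\Theta=\al_n(k)\Theta\,,\qquad a(k)Z_j\Theta=\al_n(k)Z_j\Theta+d_j(k)\Theta\,.
\]
So for $m\leq n$ the function has the form $e^{-i\w t}F(k)$, with the same bounds on $F$. In both cases Lemma \ref{loc}, applied to $F$ and $\w F$, completes the proof.
\end{proof}

\subsection{Removal of the splitting}

Let $\beta:\hh^{\oplus N}\to\hh$ be the contraction $(F_1,\dots,F_N)\mapsto\sum_j\beta_j(X/t)F_j$. The vector
\begin{equation}\label{a_star}
 \Psi_*(t)=\zeta^2\,U_tW(u_t)\,\Gamma(\beta)\bigotimes_{j=1}^N[\vph h_j]_t
\end{equation}
does not depend on $n$.

\begin{lem}\label{a_match}
$\|\Psi_n(t)-\Psi_*(t)\|\les t^{-1/5}$.
\end{lem}
\begin{proof}
The terms $\Xi_j\otimes Z_j\Theta$ are $O(t^{-1+4\delta})$, and may be dropped. Choose $n'<n$ with $\s_{n'}$ comparable to $t^{-1/4}$, and for $y\in\mR^3$ put
\[
 F(y,P)=\zeta_j(y)\,e^{-it\mu^{>n}(y)}\,W(f_y^{\leq n})\vph_{n'}(P)h_j(P)\,.
\]
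By \eqref{one_en} and Theorem \ref{one_vec}(i),
\[
 \chi_j=\big[F(v(P),P)\big]_t+O\big(t\s^{2-\delta}+\s_{n'}^{1-\delta}\big)\,.
\]
We have $W(f_y^{\leq n})\vph_{n'}=W(f_y^{\leq n}-f_v^{\leq n'})\psi_{n'}$, with a real argument. Each derivative of this Weyl operator produces, on its right, a field whose form factor has norm $O(\sqrt n)$. Each derivative of the phase costs $t\s\les t^\delta$. By Theorem \ref{one_vec}(ii), the derivatives of $F$ of order at most four in $y$ and at most one in $P$ are therefore
\[
 O\big(t^{4\delta}n^{5/2}\s_{n'}^{-3}\big)=O\big(t^{3/4+5\delta}\big)\,.
\]
Lemma \ref{vel} in Appendix \ref{appvel} allows us to replace $v(P)$ by $y_j$, and gives
\[
 \chi_j=\zeta_j(y_j)\,e^{-it\mu^{>n}(y_j)}\,W\big(e^{-ik\cdot x_j}f_{y_j}^{\leq n}\big)[\vph_{n'}h_j]_t+O(t^{-1/5})\,.
\]
The phases with $\mu^{>n}$ cancel those in \eqref{a_theta}. Thus
\[
 \Psi_n=\zeta^2e^{i\ga-i\im(\al,u_t)}\,\Gamma(b)W(G)\Big(\bigotimes_j[\vph_{n'}h_j]_t\otimes\W\Big)+O(t^{-1/5})\,,
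\]
where $G=(\al_n,e^{-ik\cdot x_1}f_{y_1}^{\leq n},\dots,e^{-ik\cdot x_N}f_{y_N}^{\leq n})$. By \eqref{g_al}, the sum of the components of $G$ is $G'=\al+u_t$. By Lemma \ref{loc}, both $G'-bG$ and $b^*G'-G$ are negligible. According to \eqref{sq_weyl} we may then replace $\Gamma(b)W(G)$ by $W(G')\Gamma(b)$. It remains to use \eqref{weyl}, and to replace $\vph_{n'}$ by $\vph$.
\end{proof}

\section{OUT-asymptotics of electrons and photons}\label{out}

The space and the Hamiltonian of $N$ free electrons are
\[
 \Hc_\el=L^2\big(\{|P|<p_0\};\mC^2\big)^{\otimes N}\,,\qquad H_\el=\sum_jE(P_j)\,.
\]
To map this space into $\Hc$, we have to place the photons of the $N$ vectors $\vph$ in one Fock space. For distinct points $x_j$, let $\mathbf 1_j$ be the indicator of the set of points closer to $x_j$ than to the other $x_l$. With $P_\perp$ the transverse projection in $L^2(\mR^3;\mC^3)$, the map
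\[
 \iota_x(F_1,\dots,F_N)=P_\perp\sum_j\mathbf 1_j(X)F_j
\]
is a contraction from $\hh_0^{\oplus N}$ to $\hh_0$. We define a contraction $\Jc:\Hc_\el\to\Hc$ by
\[
 \Jc(h_1\otimes\dots\otimes h_N)(x)=\Gamma(\iota_x)\bigotimes_j[\vph h_j]_0(x_j)\,.
\]

\begin{thm}\label{out_thm}
There is $e_0>0$, depending only on $\kappa$ and $p_0$, such that the following holds for $0<e\leq e_0$ and every $N$. For all $h\in\Hc_\el$ and $u\in\hh_0$ the limit
\begin{equation}\label{out_lim}
 \W^\out\big(h\otimes W(u)\W\big)=\lim_{t\to\infty}e^{itH}\,U_t\,W(e^{-i\w t}u)\,\Jc e^{-itH_\el}h
\end{equation}
exists in norm. It defines an isometry $\W^\out:\Hc_\el\otimes\Fc(\hh_0)\to\Hc$, which intertwines the permutations of the electrons. In particular, $\W^\out$ preserves Fermi statistics.
\end{thm}
\begin{proof}
Let first $h=h_1\otimes\dots\otimes h_N$ and $u$ be as in Section \ref{app}. Such $h$ form a total set. By Lemmas \ref{a_cook} and \ref{a_match}, for $t,t'\in[T_n,T_{n+1}]$,
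\[
 \|e^{itH}\Psi_*(t)-e^{it'H}\Psi_*(t')\|\les T_n^{-1+7\delta}+T_n^{-1/5}\,.
\]
The sequence $T_n$ grows geometrically, so $e^{itH}\Psi_*(t)$ converges.

Write $\Jc_t=\Jc e^{-itH_\el}$ and $\mathbf v=(v(P_1),\dots,v(P_N))$. We claim that, as $t\to\infty$,
\begin{gather}
 F(x/t)\Jc_th-\Jc_tF(\mathbf v)h\to0\,,\label{out_a}\\
 \zeta^2\Gamma(\beta)\bigotimes_j[\vph h_j]_t-\Jc_th\to0\,,\qquad \|\Jc_th\|\to\|h\|\,.\label{out_b}
\end{gather}
Here $F$ is any bounded function which is continuous at admissible points.

All operators involved are uniformly bounded. We may therefore replace each $\vph h_j$ by an approximating finite sum of terms $\theta(P)\xi$, where $\theta$ is smooth and supported in $\supp h_j$, and $\xi$ is a spinor times $a^*(w_1)\cdots a^*(w_r)\W$, with $w_i\in\hh_0$. The packet of such a term is a scalar packet multiplied by $e^{-iP_f\cdot x_j}\xi$. Lemma \ref{vel} shows that the product of these packets is asymptotically supported where $\zeta=1$. It also gives \eqref{out_a} for smooth product functions $F$, and the general case follows by uniform approximation on $\supp\zeta$.

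On $\supp\zeta$, both $\beta_j(\cdot/t)$ and $\mathbf 1_j$ equal $1$ within the distance $dt$ of $x_j$, and the functions with other indices vanish there. Consider the vector $e^{-ik\cdot x_j}w_i$, placed in the $j$th summand. Each of $\beta$, $\iota_x$ and $\beta^*\beta$ leaves it unchanged, up to an error which tends to zero uniformly. Since $\Gamma(\beta)^*\Gamma(\beta)=\Gamma(\beta^*\beta)$, this proves \eqref{out_b}.

By \eqref{a_star} and \eqref{out_b} the limit \eqref{out_lim} exists for our $h$ and $u$. By boundedness it exists for all $h$, and \eqref{out_a} extends likewise. The second relation in \eqref{out_b} says that $(1-\Jc_t^*\Jc_t)^{1/2}h\to0$, so it too extends to all $h$.

For any $u\in\hh_0$ we have $(u_t,e^{-ik\cdot x_j}w_i)\to0$ uniformly on $\supp\zeta$. This follows by integration by parts for smooth functions vanishing near $k=0$, and then by density. Thus $a(u_t)$ tends to zero on the above approximations of $\Jc_th$, which contain a bounded number of photons. Normal ordering of $W(u_t)$ gives
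\[
 \big(\Jc_th,W(u_t)\Jc_th'\big)\to(h,h')\,\big(\W,W(u)\W\big)\,.
\]
By \eqref{weyl}, the scalar products of the vectors on the right of \eqref{out_lim} therefore tend to those of the vectors $h\otimes W(u)\W$. This extends the convergence to all $u$, and proves isometry. Finally, $H$, $U_t$ and $\Jc$ are symmetric under permutations.
\end{proof}

The next theorem shows that the labels of these states are values of asymptotic observables. The function $\ff_{\mathbf v}=\sum_jf_{v(P_j)}$ depends on the momenta in $\Hc_\el$.

\begin{thm}\label{out_prop}
Under the assumptions of Theorem \ref{out_thm} one has:
\begin{itemize}
\item[(i)] For each bounded continuous function $F$,
\[
 \slim_{t\to\infty}e^{itH}F(x/t)e^{-itH}\,\W^\out=\W^\out F(\mathbf v)\,.
\]
\item[(ii)] For each smooth $u\in\hh_0$ with compact support not containing $k=0$,
\[
 \slim_{t\to\infty}e^{itH}W(u_t)e^{-itH}\,\W^\out=\W^\out e^{2i\im(u,\ff_{\mathbf v})}W(u)\,.
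\]
Thus the outgoing annihilation operator is represented by $a(k)-\ff_{\mathbf v}(k)$.
\item[(iii)] For all real $\tau$, $e^{-i\tau H}\W^\out=\W^\out e^{-i\tau(H_\el+H_{\mathbf v})}$, where
\[
 H_{\mathbf v}=\int\w\,\big(a(k)-\ff_{\mathbf v}(k)\big)^*\big(a(k)-\ff_{\mathbf v}(k)\big)\,dk\,.
\]
\end{itemize}
\end{thm}
\begin{proof}
Statement (i) follows from \eqref{out_a}, since $F(x/t)$ commutes with $U_t$ and with the Weyl operators.

For (ii), note that $W(u_t)U_t=e^{-2i\im(u_t,\al)}U_tW(u_t)$, and that $(u_t,\al)\to-(u,\ff_y)$ locally uniformly in admissible $y$. Then apply \eqref{out_a}.

For (iii), we replace $t$ by $t+\tau$ in \eqref{out_lim} and compare $U_{t+\tau}$ with $U_t$, for $y$ in a compact admissible set. By Lemma \ref{g_phase}, $\ga(t+\tau,x)-\ga(t,x)\to0$. Put $w_y=(1-e^{-i\w\tau})\ff_y\in\hh_0$. The bracket in \eqref{g_al} is $O(\min(1,\w t))$, so $\|\al\|^2\les\log t$, and
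\[
 \al(t+\tau,x)=\al(t,x)+e^{-i\w t}w_y+O(t^{-1}\log t)\,.
\]
By the Riemann--Lebesgue lemma, $\im(\al,e^{-i\w t}w_y)$ tends to $-\vartheta_y$, where $\vartheta_y=\int|\ff_y|^2\sin(\w\tau)\,dk$. On the approximating vectors of the previous proof we thus have
\[
 U_{t+\tau}=U_t\,e^{-i\vartheta_y}W(e^{-i\w t}w_y)+o(1)\,.
\]
Both $\vartheta_y$ and $w_y$ are continuous in $y$. A partition of unity and \eqref{out_a} give
\[
 e^{-i\tau H}\W^\out=\W^\out e^{-i\tau H_\el}e^{-i\vartheta_{\mathbf v}}W(w_{\mathbf v})e^{-i\tau H_f}\,.
\]
The product of the last three factors is $e^{-i\tau H_{\mathbf v}}$, as one checks by differentiation.
\end{proof}

\section{Conclusions and discussion}\label{diss}

We have constructed the outgoing states of any number of electrons and photons in the Pauli--Fierz model without infrared cutoff. The incoming states are obtained by time reversal. In the radial gauge, that is after multiplication by $U_t^*$, these solutions tend in norm to free wave packets. Each electron keeps only the Fock vector $\vph(P)$, which does not depend on the other electrons.

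When the result is read in the Coulomb gauge, the familiar infrared structures reappear as parts of $U_t$. The two terms in \eqref{g_al} are the fields carried by the charges and the Bloch--Nordsieck cloud. The function \eqref{g_ga} contains the Dollard phase, together with its correction due to the exchange of transverse photons. By Theorem \ref{out_prop}, the total energy is the sum of the renormalized energies of the electrons and the free energy of the outgoing radiation.

Of the two ingredients of \cite{her23} we have used only the gauge. The other one is a representation in which the infrared tail of the free field is an independent quantum variable. We have kept the Fock representation at time zero, and accordingly the outgoing tail in Theorem \ref{out_prop}(ii) is determined by the velocities.

The result has three limitations. The ultraviolet cutoff is fixed, and the momenta stay below the threshold of Cherenkov radiation. The charge is small, although this is used only for the one-electron results of Section \ref{one}. Finally, we have not characterized the range of $\W^\out$, so asymptotic completeness and the unitarity of the scattering operator remain open.

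\setcounter{subsection}{0}
\renewcommand{\thesubsection}{\Alph{subsection}}
\section*{Appendix}

\subsection{Localization of hard photons}\label{apploc}

\begin{lem}\label{loc}
Let $\s$ be comparable to $t^{-1+\delta}$. Let $F(k)$ take values in a Hilbert space, be supported in $\s/2\leq|k|\leq\mathrm{const}$, and satisfy $\|\p_k^rF\|_{L^2}\les t^{r_0}\s^{-r}$ for all $r$, with $r_0$ fixed. Let $\theta$ be a smooth function on $\mR^3$, constant outside a compact set.
\begin{itemize}[itemsep=0pt]
\item[(i)] If $|x|\leq t$ and $\theta$ vanishes within the distance $d$ of $x/t$, then $(1+|k|)\theta(X/t)e^{-ik\cdot x}F$ is negligible.
\item[(ii)] If $\theta$ vanishes within the distance $d$ of the unit sphere, then $(1+|k|)\theta(X/t)e^{-i\w t}F$ is negligible.
\end{itemize}
Each bound is linear in finitely many of the norms $\|\p_k^rF\|_{L^2}$, so it may be integrated over parameters.
\end{lem}
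\begin{proof}
At the position $z$, the two wave functions are integrals of $F$ with the phases $k\cdot(z-x)$ and $k\cdot z-\w t$. For $z/t\in\supp\theta$, the $k$-gradients of these phases are bounded below by a multiple of $t+|z|$. Their derivatives of order $r\geq2$ are $O(t\s^{1-r})$. Each integration by parts thus gains a factor $[\s(t+|z|)]^{-1}$. The same holds for the first derivatives in $z$, which control the factor $|k|$.
\end{proof}

\subsection{Position and velocity of a wave packet}\label{appvel}

\begin{lem}\label{vel}
Let $F(y,P)$ take values in $\mC^2\otimes\Fc(\hh)$ and have compact support in $\mR^3\times\{|P|<p_0\}$. Then
\[
 \Big\|[F(y,\cdot)]_t(x)\big|_{y=x/t}-[F(v(\cdot),\cdot)]_t(x)\Big\|_{L^2(dx)}
 \les\frac1t\sum_{r\leq4,\ s\leq1}\|\p_y^r\p_P^sF\|_{L^2(dy\,dP)}\,.
\]
\end{lem}
\begin{proof}
Extend $E$ to $\mR^3$ with bounded second derivatives. Multiplication of $[G]_t$ by $e^{ia\cdot x/t}$ replaces $G(P)$ by
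\[
 e^{it[E(P)-E(P-a/t)]}\,G(P-a/t)\,.
\]
In $L^2$ this differs from $e^{ia\cdot v(P)}G(P)$ by $O\big(t^{-1}(|a|^2\|G\|+|a|\,\|\nabla G\|)\big)$. Write $F$ as a Fourier integral in $y$, and integrate this bound over $a$. The lemma follows by the Schwarz inequality, since $(1+|a|)^{-4}$ is integrable.
\end{proof}

\subsection{Second quantization of a contraction}\label{appsq}

Let $b$ be a contraction between two one-photon spaces. The operator $\Gamma(b)$ acts as $b\otimes\dots\otimes b$ on each sector with a fixed number of photons. For $G$ in the first space and $G'$ in the second one has
\begin{equation}\label{sq_field}
\begin{aligned}
 a^*(G')\Gamma(b)-\Gamma(b)a^*(G)&=a^*(G'-bG)\Gamma(b)\,,\\
 a(G')\Gamma(b)-\Gamma(b)a(G)&=\Gamma(b)\,a(b^*G'-G)\,.
\end{aligned}
\end{equation}
Differentiating $W((1-s)G')\Gamma(b)W(sG)$ with respect to $s$ and using \eqref{sq_field}, we obtain
\begin{multline}\label{sq_weyl}
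 \big\|\big[W(G')\Gamma(b)-\Gamma(b)W(G)\big]\xi\big\|\\
 \les\big(\|G'-bG\|+\|b^*G'-G\|\big)(1+\|G\|)\,\|(\Nc+1)^{1/2}\xi\|\,.
\end{multline}
For bounded $c$, let $d\Gamma(b,c)$ be the sum of the products in which one factor $b$ is replaced by $c$. On a symmetric $r$-photon vector $\xi_r$ we have $\|d\Gamma(b,c)\xi_r\|\leq r\|(c\otimes1)\xi_r\|$. Hence
\begin{equation}\label{sq_dG}
 \|d\Gamma(b,c)\xi\|^2\leq\big(\Nc\xi,d\Gamma(c^*c)\xi\big)\leq\|c\|\,\|\Nc^{3/2}\xi\|\,\|c\,a(\cdot)\xi\|\,.
\end{equation}
In the last factor $c$ acts on the argument of the annihilation operator.

\end{document}
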